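\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lma}{Lemma}[section]
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\def\K{K\"ahler }
\def\KR{K\"ahler-Ricci }
\def\Ric{\operatorname{Ric}}
\def\tr{\operatorname{tr}}
\def\p{\partial}
\def\ddc{\sqrt{-1}\partial\bar\partial}
\def\heat{\left(\frac{\p}{\p t}-\Delta\right)}
\def\e{\varepsilon}
\def\Tor{\mathcal{T}}

\begin{document}

\title[K\"ahler-Ricci flow under an upper curvature bound]
{Existence of the K\"ahler-Ricci flow under an upper bound for the holomorphic sectional curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every complete \K metric with holomorphic sectional curvature at most $\kappa\ge0$ is the initial metric of a complete \KR flow on $[0,\frac{2}{(n+1)\kappa})$. This time is optimal, and it is infinite when $\kappa=0$. No lower curvature bound, volume condition or special exhaustion function is assumed. If the upper bound is negative, then every \K metric on the manifold, complete or not, starts a longtime flow which is instantaneously complete and converges after rescaling to a K\"ahler-Einstein metric. The proofs use a conformal cutoff that evolves by the heat equation.
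\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the \KR flow $\p_tg=-\Ric(g)$ on a complete \K manifold $(M^n,h)$ whose holomorphic sectional curvature $H_h$ is bounded from above. For compact manifolds the effect of such a bound is well understood. By Wu-Yau \cite{WY1} and Tosatti-Yang \cite{TY}, the canonical bundle is ample if $H_h<0$ and nef if $H_h\le0$. Nomura \cite{No} gave proofs by the flow. The recent preprints \cite{OAI,QT} derive ampleness from Kobayashi hyperbolicity alone.

On a noncompact manifold even short time existence is a problem, because Shi's theorem \cite{Shi} requires bounded curvature. When $H_h$ lies between two negative constants, Wu and Yau \cite{WY2} constructed a complete K\"ahler-Einstein metric, and Tong \cite{To} recovered it by the flow. Huang, Lee, Tam and Tong \cite{HLTT} allowed the curvature to be unbounded. They obtained a longtime solution when $H_h\le0$, provided that $M$ has an exhaustion function $\rho\ge1$ with
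\begin{equation}\label{e-exh}
|\p\rho|_h+|\ddc\rho|_h=o(\rho).
\end{equation}
They also proved that when $H_h\le-k<0$, any complete longtime solution converges after rescaling. What remained was to decide whether the upper bound by itself makes the flow exist.

Condition \eqref{e-exh} stands in for a lower curvature bound, and it does not follow from the upper bound. For example, the surface $dr^2+e^{2r^4}\sinh^2r\,d\theta^2$ has curvature at most $-1$ and is stochastically incomplete. So it has no exhaustion with $\Delta\log\rho\le C$ (see \cite{Gr}), and \eqref{e-exh} fails on it and on its products.

We show that the upper bound is enough. Here $H_h\le\kappa$ means $R(X,\bar X,X,\bar X)\le\kappa|X|_h^4$ for all $X\in T^{1,0}M$. Put
$$T_\kappa=\frac{2}{(n+1)\kappa}\quad\text{for }\kappa>0,\qquad T_0=\infty .$$

\begin{thm}\label{t-1}
Let $(M^n,h)$ be a complete \K manifold with $H_h\le\kappa$, where $\kappa\ge0$. Then the \KR flow has a smooth solution $g(t)$ on $M\times[0,T_\kappa)$ with $g(0)=h$. For each $S<T_\kappa$ there is $c>0$, depending only on $n$ and $\kappa S$, such that $g(t)\ge ch$ on $M\times[0,S]$. In particular, each $g(t)$ is complete.
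\end{thm}

The Fubini-Study metric with $H=\kappa$ becomes extinct exactly at $T_\kappa$. So the time cannot be improved. When the upper bound is nonpositive, the initial metric need not be comparable to $h$.

\begin{thm}\label{t-2}
Let $(M^n,h)$ be a complete \K manifold and let $g_0$ be a \K metric on $M$.
\begin{enumerate}
\item[(a)] If $H_h\le0$ and $g_0\ge h$, then the \KR flow has a smooth solution on $M\times[0,\infty)$ with $g(0)=g_0$ and $g(t)\ge\frac1nh$.
\item[(b)] If $H_h\le-k<0$ and $g_0$ is arbitrary, possibly incomplete, then the \KR flow has a smooth solution on $M\times[0,\infty)$ with $g(0)=g_0$ and
$$g(t)\ge\frac{(n+1)k}{2n}\,t\,h .$$
As $t\to\infty$, $t^{-1}g(t)$ converges in $C^\infty_{loc}$ to a complete \K metric $g_\infty$ with $\Ric(g_\infty)=-g_\infty$.
\end{enumerate}
\end{thm}

For $n=1$, part (b) goes back to Topping \cite{Top} and Giesen-Topping \cite{GT}. Huang, Lee and Tam \cite{HLT} obtained higher dimensional versions under further assumptions on a background metric. Its last assertion also removes the lower curvature bound from the existence theorem of \cite{WY2}.

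The same method solves the continuity equation of La Nave-Tian \cite{LaT}. We need this for the optimal time in Theorem \ref{t-1}.

\begin{thm}\label{t-3}
Let $(M^n,h)$ and $\kappa$ be as in Theorem \ref{t-1}, and let $0<T<T_\kappa$. Then there is a complete \K metric $\omega$ on $M$ with
$$\omega=h-T\Ric(\omega),\qquad \omega\ge\frac1n\Big(1-\frac T{T_\kappa}\Big)h .$$
Consequently $4\pi\,c_1(M)\cdot\Sigma\le(n+1)\kappa\int_\Sigma h$ for every compact curve $\Sigma\subset M$. If $\kappa=0$, then $K_M$ is nef on every compact complex submanifold.
\end{thm}

Let us describe the method. As in \cite{Ho,LT,HLTT}, we complete a large bounded domain by a conformal factor and run a Hermitian flow on it. The Schwarz lemma for that flow has error terms containing the complex Hessian of the cutoff function. This is the reason for \eqref{e-exh}. The new step is to let the cutoff function $\xi$ solve the heat equation of the unknown metric, and to let the conformal factor move with it. Bochner's formula for $|\p\xi|^2$ then contains the good term $-|\p\bar\p\xi|^2$, which absorbs all of these errors. Only the \emph{gradient} of the initial cutoff has to be small, and completeness provides that. Coupling the Ricci flow to a heat equation is familiar from List \cite{Li}, and absorbing a Hessian by adding a gradient term is used, for instance, by Chen-Cheng \cite{CC}. We make no claim about uniqueness, or about curvature bounds for the solutions.

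The coupled system is set up in Section \ref{s-short} and estimated in Section \ref{s-est}. Section \ref{s-exist} contains the basic existence theorem. Theorems \ref{t-2} and \ref{t-3} are completed in Section \ref{s-KE}, and Theorem \ref{t-1} in Section \ref{s-time}.

\section{Short time existence lemma}\label{s-short}

From now on $(M^n,h)$ is a connected complete \K manifold with $H_h\le\kappa$ for some $\kappa\in\mathbb R$. We identify a Hermitian metric $g$ with its $(1,1)$-form. We write $\Ric(g)=-\ddc\log\det g$ and $\Delta=\Delta_g=\tr_g\ddc$. Norms without subscript are taken with respect to $g$, and
$$\tau=\tr_gh,\qquad\text{so that}\qquad \tfrac1n\tau^2\le|h|^2\le\tau^2 .$$

It is convenient to study the twisted flow
\begin{equation}\label{e-flow}
\p_tg=-\Ric(g)+ah,\qquad g(0)=g_0,
\end{equation}
where $a\ge0$ is a constant. By Royden's lemma \cite{Ro}, for every Hermitian metric $g$,
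$$g^{i\bar j}g^{k\bar l}R^h_{i\bar jk\bar l}\le\frac\kappa2\left(\tau^2+|h|^2\right).$$
Hence
\begin{equation}\label{e-K}
g^{i\bar j}g^{k\bar l}R^h_{i\bar jk\bar l}-a|h|^2\le K\tau^2
\end{equation}
holds, with a constant $K\ge 0$, in each of the following two cases:
\begin{enumerate}
\item[(I)] $a=0$, $\kappa\ge0$ and $K=\kappa$.
\item[(II)] $\sigma:=\frac1n\left(a-\frac{n+1}2\kappa\right)>0$ and $K=0$. In this case the left side of \eqref{e-K} is even at most $-\sigma\tau^2$.
\end{enumerate}
Until the end of Section \ref{s-exist} we assume (I) or (II), and $g_0$ is a \K metric with $g_0\ge h$.

We use the following form of the parabolic Evans-Krylov and Schauder estimates; see \cite{Chu}, and also \cite{SW}.

\medskip
\noindent\textbf{(R)} \emph{Let $u$ be a smooth solution of $u_t=\log\det(\chi+\ddc u)+f$ on a parabolic cylinder in $\mathbb C^n\times\mathbb R$. Suppose that $u$ is bounded, that $\chi+\ddc u$ is uniformly equivalent to the Euclidean metric, and that $\chi$ and $f$ are bounded in a parabolic H\"older norm. Then $u$ is bounded in $C^{2+\alpha,1+\alpha/2}$ on smaller cylinders, for some $\alpha>0$. If all derivatives of $\chi$ and $f$ are bounded, then so are all derivatives of $u$ on smaller cylinders. This holds up to the initial time if $u$ vanishes there.}
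\medskip

By completeness there is a smooth proper function $\rho\ge0$ on $M$ with $|\p\rho|_h\le1$. Nothing is assumed about its Hessian. If $M$ is compact we take $\rho=0$. Let $0<\e<1$ be such that $1/\e$ is a regular value of $\rho$, and put
$$\Omega=\{\rho<1/\e\},\qquad \xi_0=-\log(1-\e\rho).$$
Fix once and for all a smooth function $F$ on $\mathbb R$ with $0\le F'\le2$, with $F=0$ on $(-\infty,1]$, and with $F(s)=2s-4$ for $s\ge3$. Then
\begin{equation}\label{e-F}
2s-4\le F(s)\le2s\qquad\text{for }s\ge0 .
\end{equation}
Let $h_0=e^{F(\xi_0)}h$. By \eqref{e-F},
\begin{equation}\label{e-grad0}
|\p\xi_0|^2_{h_0}\le e^4\e^2 .
\end{equation}

Near $\p\Omega$ we have $h_0=e^{-4}(1-\e\rho)^{-2}h$. Cover $\overline\Omega$ by finitely many holomorphic charts. Around each $x\in\Omega$, rescale the coordinate ball of radius $c(1-\e\rho(x))$ to unit size, where $c>0$ is small. In these charts $h_0$ is uniformly equivalent to the Euclidean metric. All derivatives of $h_0$, of $\xi_0-\xi_0(x)$, and of any form that is smooth on $\overline\Omega$, are bounded in them. Thus $(\Omega,h_0)$ is complete with bounded geometry, with constants depending on $\e$; compare \cite{LT}. H\"older norms on $\Omega$ refer to these charts.

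We consider the following system on $\Omega$ for two functions $\varphi$ and $\xi$:
\begin{equation}\label{e-sys}
\left\{
\begin{aligned}
\p_t\varphi&=\log\frac{g^n}{h_0^n},\qquad&\varphi(0)&=0,\\
\p_t\xi&=\Delta_g\xi,&\xi(0)&=\xi_0,
\end{aligned}
\right.
\end{equation}
where
\begin{equation}\label{e-g}
g=g_0+(\lambda-1)h+t\big(ah-\Ric(h_0)\big)+\ddc\varphi,\qquad \lambda=e^{F(\xi)} .
\end{equation}
Then $g(0)\ge h_0$, these two metrics are uniformly equivalent, and
\begin{equation}\label{e-gt}
\p_tg=-\Ric(g)+(a+\dot\lambda)h .
\end{equation}
On any cylinder $U\times[0,T]$ on which $\xi<1$, the metric $g$ is \K and solves \eqref{e-flow}.

Write $\psi=\xi-\xi_0$. We call a solution \emph{regular} if, on each compact time interval, $g$ is uniformly equivalent to $h_0$, and $\varphi,\psi$ are bounded together with all their derivatives.

\begin{lma}\label{l-short}
The system \eqref{e-sys} has a regular solution for a short time. A regular solution on $[0,S)$, $S<\infty$, extends beyond $S$ if $\psi$ is bounded and $g$ is uniformly equivalent to $h_0$ on $\Omega\times[0,S)$.
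\end{lma}

\begin{proof}
We have $\lambda h=e^{F(\xi_0+\psi)-F(\xi_0)}h_0$. So the equations depend smoothly on $(\varphi,\psi)\in(C^{2+\alpha,1+\alpha/2})^2$. Their linearization has the form
$$(\varphi',\psi')\mapsto\Big((\p_t-\Delta)\varphi'+a_1\psi',\ (\p_t-\Delta)\psi'+a_2*\p\bar\p\varphi'+a_3\psi'\Big),$$
with bounded H\"older coefficients. The principal part is triangular. By the Schauder theory for scalar equations, the linearization is therefore invertible on short time intervals, with uniformly bounded inverse. The inverse function theorem gives a short time solution. Differentiating the first equation shows that $\varphi$ has two more space derivatives than $\psi$. The second equation then gives $\psi$ the same regularity as $\varphi$. Repeating this, we see that the solution is regular.

Under the hypotheses of the second statement, $\varphi$ is bounded. Also $(\p_t-\Delta)\psi=\Delta\xi_0$ is a uniformly parabolic equation with bounded right side. By the Krylov-Safonov estimate, $\psi$ is bounded in a H\"older norm up to time $S$. Then (R) bounds $g$ in a H\"older norm, and the argument above bounds all derivatives. So the solution can be restarted at $S$.
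\end{proof}

We fix a regular solution on an interval $[0,S_\e)$ which cannot be extended. On compact time intervals, $\xi_0$ is an exhaustion function of $\Omega$ with $\Delta\xi_0$ bounded. Hence the maximum principle holds on $\Omega$ for functions that are bounded above. In particular $\xi\ge0$.

\section{A-priori estimates for the coupled flow}\label{s-est}

Let $\nabla$ be the Chern connection of $g$, and let $\Psi^k_{pi}=\Gamma(h)^k_{pi}-\Gamma(g)^k_{pi}$. Define
$$\Lambda=\lambda\tau,\qquad G=|\p\xi|^2,\qquad N=|\p\bar\p\xi|^2,\qquad
P=\lambda\,h_{k\bar l}\,g^{i\bar j}g^{p\bar q}\,\Psi^k_{pi}\overline{\Psi^l_{qj}} .$$

\begin{lma}\label{l-evol}
Let $E=\sqrt N+G+\sqrt{GP}$. At any point where $\Lambda\le A$, we have
\begin{align}
\heat\Lambda&\le K\Lambda^2-P+CE,\label{e-Lambda}\\
\heat G&\le-N+CGE,\label{e-G}
\end{align}
where $C$ depends only on $n$ and $A$.
\end{lma}

\begin{proof}
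We have $\nabla_ph_{i\bar j}=\Psi^k_{pi}h_{k\bar j}$. Diagonalizing $h$ in a $g$-unitary frame gives
\begin{equation}\label{e-CS}
|\nabla h|^2\le\tau P/\lambda,\qquad |\p\tau|^2\le\tau P/\lambda .
\end{equation}
Since $\xi$ solves the heat equation, and $F'$ and $F''$ are bounded,
\begin{equation}\label{e-lam}
|\p\lambda|\le C\lambda\sqrt G,\qquad
|\dot\lambda|+|\p\bar\p\lambda|\le C\lambda(\sqrt N+G),\qquad
|(\p_t-\Delta)\lambda|\le C\lambda G .
\end{equation}

All terms in \eqref{e-g} other than $\lambda h$ are closed. So the torsion of $g$ is
$$\Tor_{ik\bar l}=\p_ig_{k\bar l}-\p_kg_{i\bar l}=\lambda_ih_{k\bar l}-\lambda_kh_{i\bar l}.$$
By \eqref{e-CS} and \eqref{e-lam},
$$|\Tor|\le C\sqrt G,\qquad
|\overline\nabla\Tor|\le C\big(\tau|\p\bar\p\lambda|+|\p\lambda||\nabla h|\big)\le CE .$$
Let $\Ric^{(2)}_{k\bar l}=g^{i\bar j}R_{i\bar jk\bar l}$ be the second Chern-Ricci curvature of $g$. The Bianchi identity (see \cite{TW}) reads
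$$R_{i\bar jk\bar l}-R_{k\bar li\bar j}=-\nabla_{\bar j}\Tor_{ik\bar l}-\nabla_k\overline{\Tor_{jl\bar i}} .$$
Therefore the tensor $Z=\Ric(g)-\Ric^{(2)}-\dot\lambda h$ satisfies
\begin{equation}\label{e-Z}
|Z|\le CE .
\end{equation}

The Chern-Lu computation gives
\begin{align*}
\Delta\tau&=g^{i\bar j}g^{p\bar q}\nabla_{\bar q}\big(\Psi^k_{pi}h_{k\bar j}\big)\\
&=\langle\Ric^{(2)},h\rangle-g^{i\bar j}g^{p\bar q}R^h_{p\bar qi\bar j}+P/\lambda .
\end{align*}
On the other hand $\p_t\tau=-\langle\p_tg,h\rangle$. By \eqref{e-gt},
\begin{equation}\label{e-tau}
\heat\tau=-P/\lambda+\langle Z,h\rangle+g^{i\bar j}g^{p\bar q}R^h_{p\bar qi\bar j}-a|h|^2 .
\end{equation}
Now
$$\heat\Lambda=\lambda\heat\tau+\tau\heat\lambda-2\operatorname{Re}\langle\p\lambda,\p\tau\rangle .$$
We have $\lambda K\tau^2\le K\Lambda^2$, because $\lambda\ge1$ and $K\ge0$. So \eqref{e-Lambda} follows from \eqref{e-K} and \eqref{e-CS}--\eqref{e-tau}.

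For $G$, we use $\nabla_p\xi_{i\bar q}=\nabla_i\xi_{p\bar q}-\Tor^k_{pi}\xi_{k\bar q}$. Bochner's formula for the $(1,0)$-form $\p\xi$ then gives
$$\Delta G\ge|\nabla\p\xi|^2+N+\Ric^{(2)}(\nabla\xi,\overline\nabla\xi)+2\operatorname{Re}\langle\p\Delta\xi,\p\xi\rangle-C|\Tor|\sqrt{NG}.$$
By \eqref{e-gt} and the heat equation,
$$\p_tG=\big(\Ric(g)-(a+\dot\lambda)h\big)(\nabla\xi,\overline\nabla\xi)+2\operatorname{Re}\langle\p\Delta\xi,\p\xi\rangle .$$
Since $a\ge0$, we obtain
$$\heat G\le-N+|Z|G+CG\sqrt N .$$
This proves \eqref{e-G}.
\end{proof}

For the rest of this section fix $T<1/(nK)$, where $1/0=\infty$, and let $A=1+n/(1-nKT)$. The next lemma is the main estimate. Its constants do not involve the geometry of $h$.

\begin{lma}\label{l-main}
Let $Q=\Lambda+G/\e$. There are $C,\e_0>0$, depending only on $n,K,T$, such that for $\e\le\e_0$, $t\le T$ and $t<S_\e$,
\begin{equation}\label{e-Q}
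Q\le\frac n{1-nKt}+C\e\le A,\qquad \heat Q\le C-\frac N2 .
\end{equation}
\end{lma}

\begin{proof}
Where $Q\le A$ we have $G\le A\e$. So Lemma \ref{l-evol} gives
$$\heat Q\le KQ^2-P-\frac N\e+C\big(\sqrt N+G+\sqrt{GP}\big).$$
Now $C\sqrt N\le\frac N{2\e}+\frac12C^2\e$ and $C\sqrt{GP}\le P+\frac14C^2A\e$. Hence, where $Q\le A$,
\begin{equation}\label{e-Q2}
\heat Q\le KQ^2-\frac N{2\e}+C_1\e .
\end{equation}
Since $g(0)\ge h_0$, \eqref{e-grad0} gives $Q(0)\le n+e^4\e$. Let $y$ solve $y'=Ky^2+C_1\e$ with $y(0)=n+e^4\e$. For small $\e$ we have $y\le n/(1-nKt)+C\e<A$ on $[0,T]$. By the maximum principle, $Q\le y$ as long as $\sup_\Omega Q\le A$. Since $\sup_\Omega Q$ is continuous in $t$, this holds on the whole interval. The second inequality in \eqref{e-Q} now follows from \eqref{e-Q2}.
\end{proof}

\begin{lma}\label{l-long}
If $\e\le\e_0$, then $S_\e>T$.
\end{lma}

\begin{proof}
Suppose $S_\e\le T$. In this proof $C_\e$ denotes constants that may depend on $\e$ and on the geometry of $\overline\Omega$, but not on $t<S_\e$. By \eqref{e-gt},
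\begin{equation}\label{e-vol}
\heat\log\frac{g^n}{h^n}=\tr_g\big(ah-\Ric(h)\big)+\dot\lambda\tau .
\end{equation}
Here $\tau\le A$ and $|\dot\lambda|\tau=F'(\xi)|\Delta\xi|\Lambda\le C\sqrt N$. Let $v=\log\big(g^n/(\lambda h)^n\big)$. It is bounded on compact time intervals. Since $(\p_t-\Delta)F(\xi)=-F''(\xi)G$, we get from \eqref{e-Q} and \eqref{e-vol} that
$$\heat(v+Q)\le C_\e+C\sqrt N-\frac N2\le C_\e .$$
So $v\le C_\e$. Together with $\Lambda\le A$, this gives
$$A^{-1}\lambda h\le g\le C_\e\lambda h .$$

It remains to bound $\psi$. If $M$ is compact then $\psi=0$, so assume that it is not. By \eqref{e-F},
$$|\p\xi|_h^2\le C_\e\lambda G\le C_\e e^{2\xi}.$$
Thus $e^{-\xi}$ has bounded gradient with respect to $h$. At each time it tends to $0$ at $\p\Omega$. Since $1/\e$ is a regular value of $\rho$, it follows that
$$e^{-\xi}\le C_\e\operatorname{dist}_h(\cdot,\p\Omega)\le C_\e(1-\e\rho)=C_\e e^{-\xi_0}.$$
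So $\psi\ge-C_\e$. Hence $\tr_gh_0\le C_\e$ and $|(\p_t-\Delta)\psi|=|\Delta\xi_0|\le C_\e$. The maximum principle gives $|\psi|\le C_\e$. Therefore $g$ is uniformly equivalent to $h_0$, and Lemma \ref{l-short} extends the solution. This is a contradiction.
\end{proof}

We next show that the region $\{\lambda>1\}$ leaves every compact set as $\e\to0$. The following barrier argument will be used three times.

\begin{lma}\label{l-barrier}
Let $\chi$ be a \K metric and let $U$ be a relatively compact open set. Let $b:U\to[0,\infty)$ be continuous and proper, with $\Delta_\chi b\le Le^{2b}$ in the barrier sense. Suppose that $u$ is smooth on $\overline U\times[0,T]$, that $u(0)=0$, and that
$$e^{\dot u/n}\le L+\Delta_\chi u .$$
Then $u\le t(2nb+L')$, where $L'$ depends only on $n,L,T$.
\end{lma}

\begin{proof}
Let $0<\delta<1$ and $L'>0$. At a first point where $u$ touches $(t+\delta)(2nb+L')$ from below, we have $\dot u\ge2nb+L'$ and $\Delta_\chi u\le2n(T+1)Le^{2b}$. Hence $e^{L'/n}\le L+2n(T+1)L$. For large $L'$ there is no such point. Let $\delta\to0$.
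\end{proof}

\begin{lma}\label{l-local}
For each compact set $D\subset M$ there is a constant $C_D$, independent of $\e$, such that for all small $\e$,
$$A^{-1}h\le g\le C_Dh,\qquad \xi\le C_D\sqrt\e\qquad\text{on }D\times[0,T].$$
\end{lma}

\begin{proof}
The lower bound for $g$ follows from $\Lambda\le A$. For the rest, we work on a fixed closed coordinate ball $\{|z|\le1\}$. We take $\e$ so small that $\xi_0\le C\e\le1$ on it. The function $b=-\log(1-|z|^2)$ satisfies $0\le\ddc b\le Ce^{2b}h$. Constants may depend on the ball but not on $\e$. By a covering argument, an estimate proved on $\{|z|\le\frac12\}$ for every such ball holds on every compact set.

\emph{Step 1: $\lambda$ is locally bounded.} Where $\xi\ge b$, \eqref{e-F} gives
$$\Delta b\le Ce^{2b}\Lambda/\lambda\le C_2 .$$
So $\xi-b-2-(C_2+1)t$, which is negative at $t=0$ and near $|z|=1$, cannot reach zero. Hence $\lambda\le C$ on compact sets.

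\emph{Step 2: $g$ is locally bounded.} Let $u=\int_0^t\log(g^n/h^n)\,ds=\varphi+ntF(\xi_0)$. Then
\begin{equation}\label{e-u}
g=g_0+(\lambda-1)h+t\big(ah-\Ric(h)\big)+\ddc u .
\end{equation}
By Step 1, on compact sets we have $e^{\dot u/n}\le\tr_hg\le C+\Delta_hu$. So Lemma \ref{l-barrier} gives $u\le Ct$ on compact sets.

The function $W=t\dot u-u=t\dot\varphi-\varphi$ is bounded on $\Omega\times[0,T]$. By \eqref{e-vol} and \eqref{e-u},
$$\heat W=t\dot\lambda\tau+n-\tr_g\big(g_0+(\lambda-1)h\big)\le n+Ct\sqrt N .$$
By \eqref{e-Q} it follows that $(\p_t-\Delta)(W+tQ)\le C$ on $\Omega$. Hence $W\le Ct$, and so $\dot u\le u/t+C\le C$ on compact sets. Together with $\tau\le A$, this gives $g\le Ch$ on compact sets.

\emph{Step 3: $\xi$ is locally small.} By Step 2 and $G\le A\e$, the oscillation of $\xi(\cdot,t)$ on $\{|z|\le1\}$ is at most $C_3\sqrt\e$. Consider
$$Y=\xi-2C_3\sqrt\e\,|z|^2-C_4\sqrt\e\,t .$$
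At each time, $Y$ is smaller on $|z|=1$ than at the centre. Since $\tau\le A$, we have $(\p_t-\Delta)Y<0$ if $C_4$ is large. So $Y$ attains its maximum at $t=0$. Therefore $\xi\le C\sqrt\e$ on the ball.
\end{proof}

\section{Existence of the \KR flow}\label{s-exist}

\begin{thm}\label{t-exist}
Let $(M^n,h)$ be a complete \K manifold with $H_h\le\kappa$, and let $a,K$ be as in {\rm(I)} or {\rm(II)}. For any \K metric $g_0\ge h$, the flow \eqref{e-flow} has a smooth \K solution on $M\times[0,\frac1{nK})$ with
$$\tr_{g(t)}h\le\frac n{1-nKt}.$$
\end{thm}

\begin{proof}
By Sard's theorem there is a sequence $\e_i\to0$ such that each $1/\e_i$ is a regular value of $\rho$. Let $g_i$ be the corresponding metrics \eqref{e-g}. Fix $T<1/(nK)$ and a bounded open set $U$.

For large $i$, the metric $g_i$ is defined on $U\times[0,T]$, by Lemma \ref{l-long}. By Lemma \ref{l-local} we have $\xi<1$ there. So $g_i$ is a \K solution of \eqref{e-flow} on $U\times[0,T]$, and it is equivalent to $h$ uniformly in $i$. Applying (R) to the potential $u$ in \eqref{e-u}, we obtain uniform bounds for all derivatives of $g_i$ on compact subsets of $U\times[0,T]$.

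A diagonal subsequence therefore converges smoothly on compact subsets of $M\times[0,\frac1{nK})$. The bound for the trace follows from \eqref{e-Q}.
\end{proof}

Case (I) with $\kappa=0$ is Theorem \ref{t-2}(a). It also proves Theorem \ref{t-1} for $\kappa=0$.

\begin{rem}
In \cite{HLTT} the metric $h$ is allowed to be Hermitian, and the proof above adapts to that setting. Let $a=0$ and let $h$ be a complete Hermitian metric satisfying \eqref{e-K}. By \cite[Lemma 3.2]{HLTT}, the curvature and torsion condition of that paper gives \eqref{e-K} with $K=0$. Assume that $g_0$ is K\"ahler, that $h\le g_0\le Ch$, and that $|\nabla^hg_0|_h$ is bounded.

Replace $(\lambda-1)h$ by $(\lambda-1)g_0$ in \eqref{e-g}. Since $\nabla g_0=\nabla^hg_0+\Psi*g_0$, Lemma \ref{l-evol} holds with $E+\sqrt G$ in place of $E$. The last term of \eqref{e-Q2} becomes $C_1\sqrt\e$, where the constant now depends on these bounds. The remaining arguments are unchanged. So \eqref{e-exh} is not needed in this case either.
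\end{rem}

\section{Existence of the K\"ahler-Einstein metric}\label{s-KE}

The solutions above may have unbounded curvature. We use the following maximum principles, which need no curvature bound.

\begin{lma}\label{l-max}
Let $g(t)$, $t\in[0,S]$, be a smooth family of \K metrics with $\p_tg\ge-\Ric(g)$ and $g(t)\ge ch$ for some $c>0$. Let $Y$ be continuous on $M\times[0,S]$ and smooth for $t>0$.
\begin{enumerate}
\item[(i)] If $Y$ is bounded above and $(\p_t-\Delta)Y\le0$, then $Y\le\sup_MY(\cdot,0)$.
\item[(ii)] If $(\p_t-\Delta)Y\le-\alpha Y^2+\beta$ where $Y>0$, with $\alpha>0$ and $\beta\ge0$, then
$$tY\le\frac{1+\sqrt{1+4\alpha\beta S^2}}{2\alpha}.$$
\end{enumerate}
\end{lma}

\begin{proof}
By Perelman \cite[Lemma 8.3]{Pe}, the distance $d_t$ from a fixed point satisfies $(\p_t-\Delta)d_t\ge-C$, in the barrier sense, outside a small ball. The constant depends only on the geometry near that point. The proof uses the flow only through the inequality $\p_tg\ge-\Ric(g)$.

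Smoothing $d_t$ near the point and adding a multiple of $t$, we get a proper supersolution of the heat equation. This gives (i). Statement (ii) is \cite[Lemma 5.1]{HLTT}, which follows Chen \cite{Ch}. Its proof uses only the same inequality for $d_t$.
\end{proof}

For a \K solution of \eqref{e-flow}, formula \eqref{e-tau} holds with $\lambda=1$ and $Z=0$. With \eqref{e-CS} it gives
\begin{equation}\label{e-log}
\heat\log\tau\le K\tau .
\end{equation}
In case (II) it also gives $(\p_t-\Delta)\tau\le-\sigma\tau^2$. Moreover, $Y=\p_t\log\det g$ satisfies
$$\heat Y=-|\p_tg|^2\le-\frac1nY^2 .$$
So in case (II), Lemma \ref{l-max}(ii) shows that any solution with $g\ge ch$ satisfies
\begin{equation}\label{e-decay}
\tau\le\frac1{\sigma t},\qquad \p_t\log\det g\le\frac nt .
\end{equation}

The next lemma is a twisted version of the convergence theorem of \cite{HLTT}.

\begin{lma}\label{l-conv}
Let $g(t)$ be a \K solution of \eqref{e-flow} on $M\times[0,\infty)$ satisfying \eqref{e-decay}. Then $t^{-1}g(t)$ converges in $C^\infty_{loc}$ to a \K metric $g_\infty\ge\sigma h$ with $\Ric(g_\infty)=ah-g_\infty$.
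\end{lma}

\begin{proof}
By \eqref{e-decay}, the function $v=\log\big(g^n/(th)^n\big)$ is nonincreasing in $t$ and bounded below. So it converges to a function $v_\infty$, and $t^{-1}g(t)$ is locally uniformly equivalent to $h$ for $t\ge1$.

For $s\ge1$, the metrics $s^{-1}g(st)$, $1\le t\le2$, solve the same equation. They are given by
$$s^{-1}g(st)=s^{-1}g(1)+(t-s^{-1})\big(ah-\Ric(h)\big)+\ddc\Big(s^{-1}\int_1^{st}v\,dr\Big),$$
and the potential here is locally bounded, uniformly in $s$. So (R) bounds all derivatives of $t^{-1}g(t)$ locally for $t\ge2$. Hence $v\to v_\infty$ in $C^\infty_{loc}$. The same formula with $t=1$ then shows that
$$s^{-1}g(s)\to g_\infty:=ah-\Ric(h)+\ddc v_\infty .$$
Finally $g_\infty^n=e^{v_\infty}h^n$, which gives the stated equation.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t-3}]
Take $a=1/T$ and $g_0=h$. We are in case (II), with $T\sigma=\frac1n(1-T/T_\kappa)$. By Theorem \ref{t-exist}, \eqref{e-decay} and Lemma \ref{l-conv}, the metric $\omega=Tg_\infty$ has the required properties. The form $\Ric(\omega)$ represents $2\pi c_1(M)$. So the other assertions follow by restricting $h-T\Ric(\omega)>0$ and letting $T\to T_\kappa$.
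\end{proof}

\begin{proof}[Proof of Theorem \ref{t-2}{\rm(b)}]
Here $a=0$ and $\sigma=\frac{(n+1)k}{2n}$. For $0<\delta<1$, apply Theorem \ref{t-exist} with $\delta h$ in place of $h$. We obtain a longtime \KR flow $g=g_\delta$ with $g(0)=g_0+\delta h$ and $g\ge\frac\delta nh$. It satisfies \eqref{e-decay}.

We claim that $g_\delta$ is equivalent to $h$ on compact subsets of $M\times[0,\infty)$, uniformly in $\delta$. Given the claim, (R) gives a smooth subsequential limit as $\delta\to0$. The limit has initial metric $g_0$ and satisfies \eqref{e-decay}, so Lemma \ref{l-conv} finishes the proof.

To prove the claim, let $u=\int_0^t\log(g^n/h^n)\,ds$. Then
$$g=g_0+\delta h-t\Ric(h)+\ddc u .$$
By Lemma \ref{l-barrier}, $u\le Ct$ on compact sets. By \eqref{e-decay} we have $\p_t(t\dot u-u)\le n$, so $\dot u\le u/t+n\le C$ on compact sets. This bounds the volume form from above. In view of \eqref{e-decay}, it only remains to bound $\tau$ locally near $t=0$.

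Work on a coordinate ball $\{|z|\le2\}$ with Euclidean metric $e$, and let $\ell=\log\tr_ge$. Formula \eqref{e-log}, with the flat metric $e$ in place of $h$, gives $(\p_t-\Delta)\ell\le0$. For small $t$, \eqref{e-decay} gives
$$\ell\le C\log(1/t),\qquad |u|\le Ct\log(1/t).$$
For small $t$ we also have $g_0-t\Ric(h)\ge2c\,e$ on the ball, for some $c>0$. Therefore
\begin{equation}\label{e-minusu}
\heat(-u)\le-\dot u+n-2c\,e^\ell\le C+n\ell-2c\,e^\ell\le C-c\,e^\ell .
\end{equation}

Put $t_j=2^{-j}$ and $r_j=2-\sum_{i>j}2^{-i/4}$. Fix $j_0$ so large that $r_{j_0}\ge1$ and the estimates above hold for $t\le t_{j_0}$. For $j\ge j_0$, choose a smooth function $\chi_j\ge0$ such that
\begin{itemize}
\item $\chi_j=0$ on $\{|z|\le r_j\}$;
\item $\chi_j=C_5j$ on $\{|z|=r_{j+1}\}$;
\item $|\ddc\chi_j|_e\le CC_5\,j2^{j/2}$.
\end{itemize}
For a large $C_5$ we have $\ell\le\chi_j$ on $\{|z|=r_{j+1}\}\times[t_{j+1},t_j]$. Let $B_j=C_6\,j2^{j/2}$ with $C_6$ large. By \eqref{e-minusu},
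$$\heat(\ell-\chi_j-B_ju)\le CB_j .$$
Let $m_j$ be the maximum of $\ell^+(\cdot,t_j)$ on $\{|z|\le r_j\}$. Apply the maximum principle on $\{|z|\le r_{j+1}\}\times[t_{j+1},t_j]$. It gives
$$\ell\le m_{j+1}+Cj^22^{-j/2}\qquad\text{on }\{|z|\le r_j\}\times[t_{j+1},t_j].$$
The errors are summable in $j$. For fixed $\delta$, we have $\limsup_jm_j\le\max_{|z|\le2}(\log\tr_{g_0}e)^+$. Hence $\ell\le C$ on $\{|z|\le1\}\times[0,t_{j_0}]$, with $C$ independent of $\delta$. This proves the claim.
\end{proof}

The limit $g_\infty$ does not depend on $g_0$, by the uniqueness theorem \cite[Theorem 5.2]{HLTT}.

\section{The optimal existence time}\label{s-time}

Let $\kappa>0$. Theorem \ref{t-exist} gives the existence time $1/(n\kappa)$. To reach $T_\kappa$, we compare the flow with the metric of Theorem \ref{t-3}.

\begin{lma}\label{l-sharp}
Let $S'\le S<T_\kappa$. Let $g(t)$ be a \KR flow on $M\times[0,S']$ with $g(0)=h$ and $\sup\tau<\infty$. Then $\tau\le C$, where $C$ depends only on $n$ and $\kappa S$.
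\end{lma}

\begin{proof}
By scaling we may assume $\kappa=1$. Let $T=\frac12(S+T_\kappa)$ and let $\omega$ be given by Theorem \ref{t-3}. Then $\Ric(\omega)\ge-\omega/T$ and $h\le C\omega$. Put $\phi=\int_0^t\log(g^n/\omega^n)\,ds$. Then
$$g=\hat\omega_t+\ddc\phi,\qquad
\hat\omega_t=h-t\Ric(\omega)=\Big(1-\frac tT\Big)h+\frac tT\,\omega .$$

We first bound $\phi$ from above. We have $e^{\dot\phi/n}\le\tr_\omega g\le C+\Delta_\omega\phi$. Let $d$ be the $\omega$-distance from a point $x$. By Laplacian comparison, $b=-\log(1-d^2)$ satisfies $\Delta_\omega b\le Ce^{2b}$ on $\{d<1\}$ in the barrier sense. So Lemma \ref{l-barrier} gives $\phi(x,t)\le Ct$, with $C$ independent of $x$.

Next we show that $\phi$ is bounded below. Let $Y=e^{-\dot\phi/n}$, so that $\tr_g\omega\ge nY$. Then
$$\heat(-\dot\phi)=\tr_g\Ric(\omega)=\frac{\tau-\tr_g\omega}T\le\frac{\tau-nY}T .$$
Hence $(\p_t-\Delta)Y\le-\frac1{2T}Y^2+C'$, where $C'$ depends on $\sup\tau$. By Lemma \ref{l-max}(ii), $tY$ is bounded. Since $\log t$ is integrable, $\phi$ is bounded below. The size of this bound will not be used.

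Finally, using $\log s\le s-1$ with $s=tY/T$, we get
\begin{align*}
\heat(-\phi)&=n\log Y+n-\tr_g\hat\omega_t\\
&\le n\log Y+n-\frac{nt}TY-\Big(1-\frac tT\Big)\tau\\
&\le n\log\frac Tt-\Big(1-\frac ST\Big)\tau .
\end{align*}
Let $B=(1-S/T)^{-1}$. By \eqref{e-log} with $K=1$, the function
$$\log\tau-B\phi-nB\int_0^t\log\frac Ts\,ds$$
is a subsolution of the heat equation. It is bounded above, and it equals $\log n$ at $t=0$. By Lemma \ref{l-max}(i) and the upper bound for $\phi$,
$$\log\tau\le\log n+B\phi+nBT\le C. \qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{t-1}]
The case $\kappa=0$ was proved in Section \ref{s-exist}, so let $\kappa>0$. Fix $S<T_\kappa$ and let $C$ be the constant of Lemma \ref{l-sharp}.

Suppose that the flow has been constructed on $[0,S']$, where $0\le S'\le S$, with $\tau$ bounded. Then $g(S')\ge C^{-1}h$. The metric $C^{-1}h$ is complete, and its holomorphic sectional curvature is at most $C\kappa$. By Theorem \ref{t-exist}, the flow continues from $g(S')$ for a further time $1/(2nC\kappa)$, with $\tau$ bounded. The two pieces join smoothly, because all time derivatives at $S'$ are determined by the equation.

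After finitely many steps we reach $S$, with $g(t)\ge C^{-1}h$ on $[0,S]$. Continuing the same solution along a sequence $S\to T_\kappa$ completes the proof.
\end{proof}

\end{document}
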